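\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Kons}{\mathrm{Konts}}
\newcommand{\uX}{\underline{X}}
\newcommand{\uC}{\underline{C}}
\newcommand{\uE}{\underline{E}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{plain}
\newtheorem*{long-theorem}{Theorem \ref{long}}
\newtheorem*{int-theorem}{Theorem \ref{integral}}

\title{The Sinha spectral sequence for knots in $\R^3$ collapses at no page}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Sinha spectral sequence for the space of long knots in $\R^3$ has a non-trivial differential of length $2^{k+1}+1$ for every $k\ge 0$. This holds in homology and in cohomology, over the integers and over every commutative ring in which $2$ is not invertible. The starting point is the mod 2 differential of length three found by Marino and Salvatore. The others are obtained from it by playing the little disks structure in homology against divided squares in cohomology.
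\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Knot invariants make up the degree zero cohomology of the space of long knots in $\R^3$, and two spectral sequences extend their study to all degrees. The first was built by Vassiliev \cite{Va} from a resolution of the space of singular knots, and he conjectured that it collapses at its first page. The second was built by Sinha \cite{Si06,Si09} from a cosimplicial space of compactified configurations, which models the Goodwillie--Weiss tower. Turchin \cite{Tu07} identified the second page of Sinha's sequence with the first page of Vassiliev's, so the corresponding question is whether Sinha's sequence collapses at $E^2$.

Rationally it does, for knots in $\R^m$ with $m\ge 3$, by work of Lambrechts, Turchin and Voli\'c \cite{LTV}, Songhafouo Tsopm\'en\'e \cite{ST} and Moriya \cite{Mo15}. Over $\F_p$, Boavida de Brito and Horel \cite{BH} proved that $d^r$ vanishes unless $r\equiv 1$ modulo $(p-1)(m-1)$. Non-trivial differentials were known for $m=2$, see for instance \cite{Mo23}. The first example for $m=3$ is due to Marino and Salvatore \cite{MS}, who found by a computer calculation that
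$$d^3:E^3_{6,8}\to E^3_{9,10}$$
is non-zero over $\F_2$. Moriya \cite{Mo25} then showed that over a field the two spectral sequences have isomorphic limit pages, so that Vassiliev's conjecture fails over $\F_2$.

This leaves room for two weaker forms of collapse. The spectral sequence might stop a few pages later. It might also collapse over $\Z$, since the source of the known differential is not the reduction of an integral class, and a differential of this kind can be the trace of an extension problem in a collapsing integral spectral sequence. We rule out both possibilities.

Write $E$ for the homology spectral sequence of long knots modulo immersions, and $\uE$ for that of long knots. There is a natural map $E\to\uE$. Let $z\in E^3_{6,8}$ be a mod 2 class such that $d^3z$ has non-zero image in $\uE$, as provided by \cite{MS}.

\begin{long-theorem}
Let $k\ge0$ and $r=2^{k+1}+1$. Over $\F_2$ the class $z^{2^k}$ survives to the $r$-th page, and it has non-zero image under
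$$d^r:E^r_{6\cdot 2^k,\;8\cdot 2^k}\longrightarrow E^r_{8\cdot 2^k+1,\;10\cdot 2^k}.$$
This image remains non-zero in $\uE^r$.
\end{long-theorem}

\begin{int-theorem}
Let $R$ be a commutative ring in which $2$ is not invertible, for example $R=\Z$. For every $k\ge 0$ the differential of length $2^{k+1}+1$ is non-zero in the Sinha spectral sequences with coefficients in $R$, in homology and in cohomology, both for long knots in $\R^3$ and for long knots modulo immersions. In particular none of these spectral sequences collapses at a finite page.
\end{int-theorem}

The case $k=0$ of the first theorem is the result of \cite{MS}, and we use it as an input. We need no further computer calculation.

Let us explain the mechanism. The total complex of a multiplicative operad has a product $a\cdot b$ and a commuting homotopy $a\circ b$ \cite{GV,McS}. If $\partial a=b$ modulo 2, then $\partial(a\cdot a+a\circ b)=b\circ b$. Hence a differential $d^ra=b$ suggests a differential $d^{2r-1}(a^2)=b\circ b$. This is the Kudo--Araki transgression; see Turchin \cite{Tu07} and Hackney \cite{Ha} for the operations involved in the present setting. The difficulty is to show that $b\circ b$ is still non-zero on that page, because the pages are unknown in these bidegrees. We do so by doubling, at the same time, a cochain which detects $b$. The cochain operations are those of Dwyer's theory of higher divided squares \cite{Dw1,Dw2}, which was developed further by Turner \cite{Tr}. The two doublings are dual to each other on primitive classes, and the class $z$ turns out to be primitive. The resulting criterion, Theorem \ref{doubling}, holds for knots in any dimension.

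To reach the integers we construct a class of order two that can be detected on every page. It is the square of $v\circ v$, where $v$ is the diagram of two crossing chords. Multiplying by a mod 2 cycle whose Bockstein is this class turns each of our differentials into a differential between Bocksteins, and such a differential is integral.

Two questions are left unanswered. We do not know whether there are non-trivial differentials at odd primes, or for knots in $\R^m$ with $m\ge4$. Moreover the comparison theorem of \cite{Mo25} is stated for limit pages over a field, so we make no claim about the later pages of Vassiliev's own spectral sequence, or about its integral version.

\medskip
Plan of the paper: Section \ref{background} fixes the cosimplicial models and recalls what we need about their first pages. Section \ref{squares} is about primitive classes and divided squares. In Section \ref{longsection} we construct the long differentials over $\F_2$, and in Section \ref{intsection} we lift them to $\Z$.

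\section{Background and Notation}\label{background}

\subsection{Cosimplicial models}
Let $X^n=\Kons_3(n)$ be the Kontsevich compactification of $\Conf_n(\R^3)$, which records the directions between pairs of points. These spaces form an operad with $X^0$ a point. A unit vector $e\in X^2=S^2$ is an associative multiplication, and it makes $X$ a cosimplicial space \cite{Si06}. The inner cofaces double a point in the direction $e$, the two outer cofaces add a point at infinity, and the codegeneracies forget a point.

For long knots one uses $\uX^n=X^n\times(S^2)^n$, in which every point carries a tangent vector and is doubled along it \cite{Si09,Sa}. Setting all tangent vectors equal to $e$ gives a cosimplicial map $f:X\to\uX$. Placing one configuration infinitely far after another in the direction $e$ gives associative products $X^s\times X^t\to X^{s+t}$ and $\uX^s\times \uX^t\to\uX^{s+t}$, and $f$ preserves them.

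For $I\subset\{1,\dots,n\}$ we write $p_I$ for the map, on $X^n$ or $\uX^n$, that keeps the points in $I$ and renumbers them in order. It is a composite of codegeneracies.

\subsection{Total complexes}
Let $C$ be the product total complex of the normalized singular chains of $X$, with differential $\partial$. Its $n$-th \emph{column} is the intersection of the kernels of the codegeneracies on the chains of $X^n$. A $q$-chain in this column has total degree $q-n$. Let $F^sC$ be the product of the columns $n\ge s$. Define $\uC$ in the same way from $\uX$. The spectral sequences of these filtered complexes are $E$ and $\uE$. As in \cite{MS} we index them so that
$$d^r:E^r_{n,q}\to E^r_{n+r,\,q+r-1}.$$

Dually, let $A$ be the sum over $n$ of the singular cochains of $\uX^n$ modulo degenerate ones. Its differential $D$ is the transpose of $\partial$, and $F_sA$ is the sum of the columns $n\le s$. For $x\in C$ and $\varphi\in A$ we abbreviate $\pair{\varphi}{fx}$ to $\pair{\varphi}{x}$.

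If $x\in F^s$ and $\partial x\in F^{s+1}$, the component of $x$ in column $s$ is a cycle. We call its class $\bar x\in E^1_{s,*}$ the \emph{leading class} of $x$. The leading class $\bar\varphi$ of a cochain $\varphi\in F_s$ with $D\varphi\in F_{s-1}$ is defined likewise, and then $\pair{\varphi}{x}=\pair{\bar\varphi}{\bar x}$.

The products above make $C$ and $\uC$ differential graded algebras, with $F^s\cdot F^t\subset F^{s+t}$, and $f$ is a map of algebras. The operad structure also gives an operation $a\circ b=\sum_i\pm\, a\circ_i b$ on $C$, of total degree $1$, with $F^s\circ F^t\subset F^{s+t-1}$. It satisfies Gerstenhaber's formula \cite{GV,McS}
\begin{equation}\label{gerst}
\partial(a\circ b)=\partial a\circ b\pm a\circ\partial b\pm\big(a\cdot b-(-1)^{|a||b|}\,b\cdot a\big),
\end{equation}
where $|\cdot|$ is the total degree. On leading classes both operations are computed in the homology operad.

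We shall certify differentials as follows.

\begin{definition}
Work over $\F_2$, and let $x\in F^sC$ satisfy $\partial x\in F^{s+r}C$. A cochain $\psi$ \emph{detects $x$ in length $r$} if
$$\psi\in F_{s+r}A,\qquad D\psi\in F_sA,\qquad \pair{D\psi}{x}=1.$$
\end{definition}

\begin{lemma}\label{detect}
Let $x$ be as in the definition.
\begin{enumerate}
\item We have $d^r[fx]\ne0$ in $\uE^r$ if and only if some $\psi$ detects $x$ in length $r$. In that case also $d^r[x]\neq0$ in $E^r$.
\item Suppose that $\psi$ detects $x$, and let $R$ be a commutative ring in which $2$ is not invertible. If $x$ is the reduction of an integral chain in $F^s$ with boundary in $F^{s+r}$, then $d^r\ne0$ in the homology spectral sequences of $X$ and $\uX$ over $R$. If $\psi$ is the reduction of an integral cochain in $F_{s+r}$ with coboundary in $F_s$, the same holds in cohomology.
\end{enumerate}
\end{lemma}

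\begin{proof}
The class $d^r[fx]$ vanishes exactly when $\partial fx\in F^{s+r+1}\uC+\partial F^{s+1}\uC$. The linear forms that annihilate this subspace are the $\psi\in F_{s+r}A$ with $D\psi\in F_sA$. This proves (1), the last assertion being naturality. Symmetrically, $x$ annihilates $F_{s-1}A+DF_{s+r-1}A$, so the cohomology differential is non-zero on $[\psi]$. The same argument applies to $f^*\psi$.

These non-vanishing arguments remain valid after extending scalars to any field of characteristic $2$. For (2), map $R$ onto its residue field at a maximal ideal containing $2$. The integral element defines a class over $R$, and its differential has non-zero image over that field.
\end{proof}

\subsection{The first pages}\label{firstpages}
The homology $H_*(X^n)$ is the multilinear part of the free Poisson algebra on $x_1,\dots,x_n$, with bracket of degree $2$. A monomial is a product of Lie words, and we call their sets of indices its \emph{blocks}. The page $E^1$ is spanned by the monomials without one-element blocks. Hence, apart from the unit, $E^1_{n,q}$ vanishes unless $q$ is even and $n\le q\le 2n-2$.

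The cohomology of $X^n$ is generated by the classes $\alpha_{ij}$, pulled back from $S^2$ along the direction from the $i$-th to the $j$-th point. We view a product of these classes as a graph. A graph pairs to zero with a monomial unless its connected components are the blocks, and then the pairing is a product over the blocks \cite{Si10}. Modulo 2 we have
\begin{equation}\label{threepoints}
\pair{\alpha_{ij}\alpha_{ik}}{[[x_i,x_j],x_k]}=1,\qquad \pair{\alpha_{ij}\alpha_{ik}}{[x_i,[x_j,x_k]]}=0 .
\end{equation}
The cohomology of $\uX^n$ has one more generator for each tangent vector, also pulled back from $S^2$. Thus the Steenrod squares of positive degree vanish on it. The integral homology and cohomology of every column of $C$, $\uC$ and $A$ are free and concentrated in even degrees. In particular $d^r=0$ for even $r$.

We use two results from the literature.

\begin{theorem}[Turchin \cite{Tu07,Tu01}; see also {\cite[\S5.4]{MS}}]\label{turchin}
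Over $\F_2$ we have $\uE^2_{n,q}=0$ for $q\ge 2n-2$, apart from the unit. The map $E^2\to\uE^2$ is onto, and $E^2$ is the tensor product of $\uE^2$ with a polynomial algebra having one generator in each bidegree $(2^j+1,2^{j+1})$, $j\ge0$. In particular $E^2_{3,4}\cong\F_2$ and $E^2_{4,6}=0$.
\end{theorem}

\begin{theorem}[Marino--Salvatore {\cite[\S5.8]{MS}}]\label{ms}
Over $\F_2$ the differential $d^3:\uE^3_{6,8}\to\uE^3_{9,10}$ is non-zero.
\end{theorem}

\section{Primitive Classes and Divided Squares}\label{squares}

Coefficients are $\F_2$ throughout this section.

\subsection{The coproduct}
For $x\in H_*(X^n)$ set
$$\Delta x=\sum_{I\subset\{1,\dots,n\}}(p_I,p_{I^c})_*\,x\ \in\ \bigoplus_i H_*(X^i)\otimes H_*(X^{n-i}).$$
This is the transpose of the shuffle product $*$ on the simplicial algebra $H^*(X^\bullet)$, so it is a chain map for $d^1$. It sends $E^1$ to $E^1\otimes E^1$, because forgetting a point after applying $(p_I,p_{I^c})$ factors through forgetting that point beforehand.

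Let $n\ge1$. We call $x$ \emph{primitive} if $\Delta x=x\otimes1+1\otimes x$. We stress that this equation is required in the homology of the spaces $X^i$, and not just up to $d^1$-boundaries.

\begin{lemma}\label{primitive}
We have $\Delta(x\cdot y)=\Delta x\cdot\Delta y$. If $x$ and $y$ are primitive, so are $x\cdot x$ and $x\circ y$.
\end{lemma}

\begin{proof}
Forgetting points in a concatenation amounts to forgetting them in each factor. This gives the first formula, and hence the claim about $x\cdot x$.

A subset of the inputs of $x\circ_iy$ is a pair $(I_0,I_1)$, where $I_0$ consists of inputs of $x$ other than $i$, and $I_1$ of inputs of $y$. On points we have
$$p_I(x\circ_iy)=p_{I_0\cup\{i\}}x\circ_i p_{I_1}y,$$
and inserting the point $X^0$ forgets the input $i$. Sum first over $I_1$, using that $y$ is primitive, and then over $I_0$ and $i$. Writing $\Delta x=\sum x'\otimes x''$, we obtain
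$$\Delta(x\circ y)=\sum (x'\circ y)\otimes x''+x'\otimes(x''\circ y).$$
Since $1\circ y=0$, this shows that $x\circ y$ is primitive when $x$ is.
\end{proof}

For $\varphi\in H^*(X^s)$ or $H^*(\uX^s)$, with $s\geq1$, the \emph{divided square} of $\varphi$ is
$$\gamma\varphi=\sum_{\{I,J\}}p_I^*\varphi\cup p_J^*\varphi ,$$
where the sum is over the unordered partitions of $\{1,\dots,2s\}$ into two subsets of size $s$.

\begin{lemma}\label{duality}
Let $x\in H_*(X^s)$ be primitive and let $\varphi\in H^*(X^s)$.
\begin{enumerate}
\item We have $\pair{\gamma\varphi}{x\cdot x}=\pair{\varphi}{x}$.
\item If $y\in H_*(X^t)$ is primitive, $t\ne s$, and $\chi\in H^*(X^t)$, then $\pair{\varphi*\chi}{x\cdot y}=\pair{\varphi}{x}\pair{\chi}{y}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the sum defining $\gamma\varphi$ we may require $1\in I$. Let $\Delta'$ be the part of $\Delta$ given by the subsets containing $1$. Then $\pair{\gamma\varphi}{x\cdot x}$ is the value of $\varphi\otimes\varphi$ on the component of arities $(s,s)$ of
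$$\Delta'(x\cdot x)=\Delta'x\cdot(x\otimes1+1\otimes x).$$
The left arity in $\Delta'x$ is positive, so $x\otimes1$ contributes nothing. The term $1\otimes x$ contributes only with the summand $x\otimes 1$ of $\Delta'x$. The value is therefore $\pair{\varphi}{x}^2$, which proves (1).

For (2), the component of arities $(s,t)$ of $\Delta x\cdot\Delta y$ is $x\otimes y$.
\end{proof}

\begin{lemma}\label{zprimitive}
Every $d^1$-cycle $x\in E^1_{6,8}$ is primitive.
\end{lemma}

\begin{proof}
Consider the component $w_i$ of $\Delta x$ of arities $(i,6-i)$, for $1\le i\le5$. By the bound $q\le2n-2$ it lies in
$$E^1_{i,\,2i-2}\otimes E^1_{6-i,\,10-2i}.$$
In particular $w_1=w_5=0$. The elements $(d^1\otimes1)w_i$ and $(1\otimes d^1)w_j$ all have different multidegrees, and their sum is zero, so each of them vanishes. There are no boundaries on the line $q=2n-2$. Hence
$$w_i\in E^2_{i,\,2i-2}\otimes E^2_{6-i,\,10-2i}.$$
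By Theorem \ref{turchin}, $w_2=w_4=0$, and $w_3$ is a multiple of $\xi\otimes\xi$, where $\xi$ generates $E^2_{3,4}$.

Pairing each subset $I$ with its complement shows that $w_3=w+Tw$ for some $w$, where $T$ exchanges the two factors. If $\lambda$ is a linear form with $\lambda(\xi)=1$, then $\lambda\otimes\lambda$ vanishes on $w+Tw$ but not on $\xi\otimes\xi$. So $w_3=0$.
\end{proof}

\subsection{Operations on cochains}
The next lemma is a truncated form of Dwyer's construction \cite{Dw1,Dw2}. We include a proof of the form that we need.

Let $B_n$ be the singular cochain complex of $\uX^n$, with differential $\delta$ and Steenrod products $\cup_i$. We identify $A$ with the Moore complex of the simplicial object $B_\bullet$, and write $D=\delta+\partial_h$. The component of $x\in A$ in column $n$ is denoted by $x_n\in B_n$. The shuffle map $\nabla$ followed by $\cup_0$ is a chain map $*:A\otimes A\to A$. It adds filtrations and induces the shuffle product on leading classes.

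\begin{lemma}\label{dwyer}
There are bilinear operations $P_j$ on $A$, for $j\ge0$, of total degree $j$, with the following properties.
\begin{enumerate}
\item $P_j(F_a,F_b)\subset F_{a+b-j}$.
\item If $\varphi\in F_s$ is a cocycle and $s\geq1$, then the component of $P_0(\varphi,\varphi)$ in column $2s$ is a cocycle representing $\gamma\bar\varphi$, where $\bar\varphi=[\varphi_s]$.
\item If $x,y\in F_N$ and $N>j$, then
$$DP_j(x,y)\equiv P_j(Dx,y)+P_j(x,Dy)+P_{j+1}(x,y)+P_{j+1}(y,x)$$
modulo $F_N$. The same holds modulo $F_{N-1}$, up to a multiple of $x_N\cup_{N-j-1}y_N$ if $j$ is even, or of $y_N\cup_{N-j-1}x_N$ if $j$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
A jointly injective pair of monotone maps $\theta:[c]\to[a]$, $\theta':[c]\to[b]$ defines an operator from $B_a\otimes B_b$ to the normalization of $B_\bullet\otimes B_\bullet$ in simplicial degree $c$. Give it degree $a+b-c$. Let $\mathcal H$ be the graded space of formal sums of such pairs, possibly infinite. The commutator with $\partial_h$ makes $\mathcal H$ a complex, and exchanging $\theta$ with $\theta'$ defines an involution $\kappa$ of it. On operators, $\kappa$ is conjugation by the exchange $T$ of tensor factors. The shuffle map $\nabla$ is an invariant cycle of degree $0$.

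Composing with $\partial_h$ lowers $c$, or raises $a$ or $b$. So the pairs with $c<\max(a,b)$ span a subcomplex $\mathcal H'$. A pair fixed by $\kappa$ has $\theta=\theta'$ injective. Hence the only fixed basis element of $\mathcal H/\mathcal H'$ in degree $k$ is $e_k=(\mathrm{id}_{[k]},\mathrm{id}_{[k]})$, and it is a cycle in this quotient. Every invariant element of degree $k$ in $\mathcal H/\mathcal H'$ is thus of the form $(1+\kappa)h+\epsilon e_k$. We can therefore choose inductively $\nabla_k\in\mathcal H$ of degree $k$ and $\epsilon_k\in\F_2$ such that, modulo $\mathcal H'$,
\begin{equation}\label{nabla}
\nabla\equiv(1+\kappa)\nabla_0+\epsilon_0e_0,\qquad [\partial_h,\nabla_k]\equiv(1+\kappa)\nabla_{k+1}+\epsilon_{k+1}e_{k+1}.
\end{equation}
Indeed, applying $[\partial_h,-]$ to each congruence shows that the left hand side of the next one is invariant.

Now define
$$P_j=\sum_{i\ge0}\cup_i\,T^j\,\nabla_{i+j}.$$
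Property (1) is clear. For (2), note that $\mathcal H'$ vanishes in degree $0$, so on $B_s\otimes B_s$ the operator $\nabla_0$ contains exactly one shuffle out of each pair exchanged by $\kappa$.

For (3), the operators $\nabla_k$ commute with $\delta$, the products $\cup_i$ commute with $\partial_h$, and $[\delta,\cup_i]=\cup_{i-1}(1+T)$. Leaving aside $\mathcal H'$ and the $e_k$, we get from \eqref{nabla}
$$[D,P_j]=\sum_{i\ge0}\cup_i\Big((1+T)T^j\nabla_{i+j+1}+T^j\big(\nabla_{i+j+1}+T\nabla_{i+j+1}T\big)\Big)=P_{j+1}(1+T).$$
On $F_N\otimes F_N$, the elements of $\mathcal H'$ and the $e_k$ with $k<N$ take values in columns below $N$, and the $e_k$ with $k>N$ vanish. The term $e_N$ occurs for $i=N-j-1$ and gives the stated error.
\end{proof}

\section{Differentials of Unbounded Length}\label{longsection}

We keep $\F_2$ coefficients. The following theorem uses only \eqref{gerst} and Lemmas \ref{detect}, \ref{primitive}, \ref{duality} and \ref{dwyer}. It therefore holds for any multiplicative operad $X$ with $X^0$ a point and any cosimplicial map $f:X\to\uX$. In particular it applies to long knots in every dimension.

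\begin{theorem}[Doubling]\label{doubling}
Let $2\le r<s$. Suppose that $a\in F^sC$ satisfies $\partial a\in F^{s+r}C$, that its leading class $\bar a$ is primitive, and that $\psi$ detects $a$ in length $r$. Put $b=\partial a$, $\varphi=D\psi$, and
$$a'=a\cdot a+a\circ b,\qquad \psi'=P_1(\psi,\psi)+P_0(\psi,\varphi).$$
Then $(a',\psi')$ satisfies the same hypotheses with $(2s,2r-1)$ in place of $(s,r)$. The leading class of $a'$ is $\bar a\cdot\bar a$, and $\partial a'=b\circ b$.
\end{theorem}

\begin{proof}
First, $2\le 2r-1<2s$. Since $a\circ b\in F^{2s+r-1}$ and $r\ge2$, the chain $a'$ lies in $F^{2s}$. By \eqref{gerst},
$$\partial a'=(b\cdot a+a\cdot b)+(b\circ b+a\cdot b+b\cdot a)=b\circ b\in F^{2s+2r-1}.$$
The leading class of $a'$ is $\bar a\cdot\bar a$, which is primitive by Lemma \ref{primitive}.

By Lemma \ref{dwyer}(1), $\psi'\in F_{2s+2r-1}$. By Lemma \ref{dwyer}(3) with $N=s+r$, we have modulo $F_{s+r}$
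\begin{align*}
DP_1(\psi,\psi)&\equiv P_1(\varphi,\psi)+P_1(\psi,\varphi),\\
DP_0(\psi,\varphi)&\equiv P_0(\varphi,\varphi)+P_1(\psi,\varphi)+P_1(\varphi,\psi).
\end{align*}
Thus $D\psi'\equiv P_0(\varphi,\varphi)$ modulo $F_{s+r}$. As $s+r<2s$, the cocycle $D\psi'$ lies in $F_{2s}$, and its leading class is $\gamma\bar\varphi$ by Lemma \ref{dwyer}(2). Finally Lemma \ref{duality}(1), applied to $f^*\bar\varphi$, gives
$$\pair{D\psi'}{a'}=\pair{\gamma\bar\varphi}{\bar a\cdot\bar a}=\pair{\bar\varphi}{\bar a}=\pair{D\psi}{a}=1.\qedhere$$
\end{proof}

We return to knots in $\R^3$. Since $d^2=0$, Theorems \ref{turchin} and \ref{ms} provide a class $z\in E^3_{6,8}$ such that $d^3z$ has non-zero image in $\uE^3$. Set
$$s_k=6\cdot2^k,\qquad r_k=2^{k+1}+1 .$$

\begin{proposition}\label{family}
For every $k\ge0$ there are a chain $a_k\in F^{s_k}C$ with $\partial a_k\in F^{s_k+r_k}C$, and a cochain $\psi_k$ detecting it in length $r_k$. The leading class of $a_k$ is primitive and represents $z^{2^k}$.
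\end{proposition}

\begin{proof}
Let $a_0\in F^6C$ represent $z$, with $\partial a_0\in F^9C$. Lemma \ref{detect}(1) provides $\psi_0$, and $\bar a_0$ is primitive by Lemma \ref{zprimitive}. Since $3<6$, we can apply Theorem \ref{doubling} repeatedly, and $(s_{k+1},r_{k+1})=(2s_k,2r_k-1)$.
\end{proof}

Lemma \ref{detect}(1) now gives our first main result.

\begin{theorem}\label{long}
Let $k\ge0$ and $r=2^{k+1}+1$. Over $\F_2$ the class $z^{2^k}$ survives to the $r$-th page, and it has non-zero image under
$$d^r:E^r_{6\cdot 2^k,\;8\cdot 2^k}\longrightarrow E^r_{8\cdot 2^k+1,\;10\cdot 2^k}.$$
This image remains non-zero in $\uE^r$.\qed
\end{theorem}

\section{Integral Coefficients}\label{intsection}

\subsection{A class of order two}
Let
$$\bar v=[x_1,x_3][x_2,x_4]\in E^1_{4,4}$$
be the diagram of two crossing chords. The integral page $E^1$ vanishes in negative total degrees, and $C$ is complete for its filtration. So $\bar v$ is the leading class of an integral cycle $v\in F^4C$ of total degree $0$. Define integral chains
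$$\sigma=v\circ v\in F^7C,\qquad y=\sigma\circ\sigma\in F^{13}C.$$
By \eqref{gerst}, $\sigma$ is a cycle of total degree $1$, and
\begin{equation}\label{y}
\partial y=\pm2\,\sigma\cdot\sigma .
\end{equation}

In the rest of this subsection we work modulo 2. The class $\bar v$ is carried by a torus $S^2\times S^2$, whose coordinates are the directions within the two blocks. A subset $I$ contributes to $\Delta\bar v$ only if it is a union of blocks, and the contributions of $\{1,3\}$ and $\{2,4\}$ cancel. Thus $\bar v$ is primitive. By Lemma \ref{primitive}, so are $\bar\sigma=\bar v\circ\bar v$ and $\bar\sigma\cdot\bar\sigma$.

We want a cocycle that evaluates non-trivially on $\sigma\cdot\sigma$. We begin on the first page, with the classical formula for a higher divided square (cf.\ \cite{Dw1}).

\begin{lemma}\label{eta}
There is a $d_1$-cycle $\eta\in H^8(\uX^7)$ with $\pair{\eta}{\bar\sigma}=1$.
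\end{lemma}

\begin{proof}
The outer faces of $\alpha_{13}\alpha_{24}\in H^4(\uX^4)$ vanish. Its inner faces are $\alpha_{12}\alpha_{13}$, $\alpha_{12}\alpha_{23}$ and $\alpha_{13}\alpha_{23}$, whose sum is zero by the Arnold relation. Passing to the Moore complex, we find a class $\omega$ that differs from $\alpha_{13}\alpha_{24}$ by a degenerate class and has all its faces equal to zero. Note that $f^*\omega$ is the sum of $\alpha_{13}\alpha_{24}$ and of graphs with an isolated vertex. Put
$$\eta=\sum_{\{I,J\}}p_I^*\omega\cup p_J^*\omega ,$$
summing over the unordered pairs of four-element sets with $I\cup J=\{1,\dots,7\}$ and $I\cap J=\{1\}$.

All faces of $\eta$ vanish. An outer face acts as an outer face on at least one factor of each summand. The inner face that merges $j$ and $j+1$ kills every summand in which these two points lie together in $I$ or in $J$, and this covers all summands when $j=1$. For $j\ge2$ the remaining summands cancel in pairs under the exchange of $j$ and $j+1$.

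By the Leibniz rule, $\bar\sigma=\sum_{i=1}^4\bar v\circ_i\bar v$ is a sum of eight monomials. Each has one block of size three and two blocks of size two. One of the small blocks is a chord of the inserted copy of $\bar v$, and the other is a chord of the outer copy, so they do not cross. Consider a summand of $f^*\eta$ that pairs non-trivially with one of these monomials. Every block not containing $1$ must then lie in $I\setminus\{1\}$ or in $J\setminus\{1\}$.

Suppose that $1$ is not in the large block. Then that block is, say, $I\setminus\{1\}$, and $J$ is the union of the small blocks. This is impossible, since the only perfect matching in $f^*\omega$ is the crossing one.

So $1$ is in the large block. Each of $I$ and $J$ then consists of $1$, another point of the large block, and a small block. Both factors must be the crossing matching, so in each of $I$ and $J$ the small block surrounds the other point of the large block. The monomials whose large block contains $1$ are
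$$[[x_1,x_3],x_6]\,[x_2,x_4][x_5,x_7],\qquad [x_1,[x_3,x_5]]\,[x_4,x_6][x_2,x_7],\qquad [x_1,[x_4,x_6]]\,[x_3,x_5][x_2,x_7].$$
For each of them exactly one pair $\{I,J\}$ meets these conditions. By \eqref{threepoints} the three contributions are $1$, $0$ and $0$.
\end{proof}

\begin{proposition}\label{chi}
There is a cocycle $\chi\in F_{14}A$ with $\pair{\chi}{\sigma\cdot\sigma}=1$.
\end{proposition}

\begin{proof}
We use the following remark twice. If $\uE^2_{n,n+d}=0$ for all $n\le N$, then every cocycle of total degree $d$ in $F_NA$ lies in $DF_{N+1}A$. This follows by removing its leading terms one column at a time. By Theorem \ref{turchin} and the vanishing in odd internal degrees, the remark applies to $(d,N)=(2,5)$ and to $(d,N)=(3,6)$.

Since $\eta$ is a $d_1$-cycle, it is the leading class of a cochain $\zeta\in F_7A$ of total degree $1$ with $D\zeta\in F_5A$. By the remark we can modify $\zeta$ by an element of $F_6A$ so that $D\zeta=0$.

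Consider $P_0(\zeta,\zeta)\in F_{14}A$. By Lemma \ref{dwyer}(3), its coboundary is congruent modulo $F_6A$ to a multiple of $\zeta_7\cup_6\zeta_7$. This cocycle represents $Sq^2[\zeta_7]\in H^{10}(\uX^7)$, which is zero. After adding a cochain in column $7$ we therefore obtain a cochain whose coboundary lies in $F_6A$ and has total degree $3$. By the remark, a further correction in $F_7A$ produces a cocycle $\chi$. Its leading class is still $\gamma\bar\zeta$, and Lemmas \ref{duality}(1) and \ref{eta} give
$$\pair{\chi}{\sigma\cdot\sigma}=\pair{\gamma\bar\zeta}{\bar\sigma\cdot\bar\sigma}=\pair{\eta}{\bar\sigma}=1.\qedhere$$
\end{proof}

\subsection{Lifting the differentials}

\begin{theorem}\label{integral}
Let $R$ be a commutative ring in which $2$ is not invertible. For every $k\ge 0$ the differential of length $2^{k+1}+1$ is non-zero in the homology and in the cohomology spectral sequences of both $X$ and $\uX$ with coefficients in $R$.
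\end{theorem}

\begin{proof}
Fix $k$, and write $a,\psi,s,r$ for the data $a_k,\psi_k,s_k,r_k$ of Proposition \ref{family}. Recall that the columns have torsion-free homology and cohomology. Hence every mod 2 cycle or cocycle in a column is the reduction of an integral one.

\medskip
\textbf{First step: two integral candidates.} Call a triple of integral chains $(x,b,c)$ in $C$ \emph{admissible at $t$} if
$$x\in F^t,\qquad \partial x=b+2c,\qquad c\in F^{t+1},\qquad b\in F^{t+r},\qquad \partial b\in F^{t+r+1}.$$
In that case $2\partial c=-\partial b$, so $\partial c\in F^{t+r+1}$ and $c$ defines a class on the integral $r$-th page.

Lift $a$ to an integral chain $x_1\in F^s$ whose component in column $s$ is a cycle. Lift $\partial a$ to $b_1\in F^{s+r}$ whose component in column $s+r$ is a cycle. Then $\partial x_1=b_1+2c_1$ for some $c_1\in F^{s+1}$, and $(x_1,b_1,c_1)$ is admissible at $s$. By \eqref{y}, the triple
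$$x_2=x_1\cdot y,\qquad b_2=b_1\cdot y,\qquad c_2=c_1\cdot y\pm x_1\cdot\sigma\cdot\sigma$$
is admissible at $s+13$, for the appropriate sign.

\medskip
\textbf{Second step: one candidate is detected.} We work modulo 2. The chain $a\cdot\sigma\cdot\sigma$ lies in $F^{s+14}$ and has boundary in $F^{s+14+r}$. With $\chi$ as in Proposition \ref{chi}, we have
$$\psi*\chi\in F_{s+14+r},\qquad D(\psi*\chi)=D\psi*\chi\in F_{s+14}.$$
The classes $\bar a$ and $\bar\sigma\cdot\bar\sigma$ are primitive, of different arities $6\cdot2^k$ and $14$. Lemma \ref{duality}(2) gives
$$\pair{D\psi*\chi}{a\cdot\sigma\cdot\sigma}=\pair{D\psi}{a}\,\pair{\chi}{\sigma\cdot\sigma}=1 .$$
Thus $d^r[f(a\cdot\sigma\cdot\sigma)]\ne0$.

Suppose that $d^r[fc_1]=0$ modulo 2. Since $y$ is a cycle modulo 2 and $f$ is a map of filtered algebras, $d^r[f(c_1\cdot y)]=0$ as well. Hence
$$d^r[fc_2]=d^r[f(a\cdot\sigma\cdot\sigma)]\neq0.$$
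In either case there is a triple $(x,b,c)$, admissible at some $t$, such that $d^r[fc]\neq0$ modulo 2. By Lemma \ref{detect}(1), some $\Psi\in F_{t+r+1}A$ detects the reduction of $c$ in length $r$. Since $c$ is integral, Lemma \ref{detect}(2) proves the theorem in homology.

\medskip
\textbf{Third step: cohomology.} Lift $\Psi$ to an integral cochain $\tilde\Psi\in F_{t+r+1}$ whose component in column $t+r+1$ is a cocycle. Lift $D\Psi$ to $\tilde\Phi\in F_{t+1}$ whose component in column $t+1$ is a cocycle. Then
$$D\tilde\Psi=\tilde\Phi+2\Theta,\qquad\Theta\in F_{t+r},\qquad 2D\Theta=-D\tilde\Phi\in F_t .$$
Since $b\in F^{t+r}$ and $r\geq2$, we have $\pair{\tilde\Phi}{b}=0$. Therefore
$$2\pair{D\Theta}{x}=-\pair{\tilde\Phi}{b+2c}=-2\pair{\tilde\Phi}{c}.$$
The integer $\pair{\tilde\Phi}{c}$ is odd, because $\Psi$ detects $c$. Modulo 2 we have $\partial x=b\in F^{t+r}$, so the reduction of $\Theta$ detects the reduction of $x$ in length $r$. Since $\Theta$ is integral, Lemma \ref{detect}(2) proves the theorem in cohomology.
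\end{proof}

\end{document}
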